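\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{mainremarks}{Remarks}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HS}{\mathbb{H}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\tr}{tr}
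\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dlog}{dlog}

\title{Lang's Conjectures for Hilbert Modular Varieties Modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove Lang's conjectures for Hilbert modular varieties of level one and large root discriminant modulo any inert prime. Outside a proper closed subset, all subvarieties are of general type, and the points over a finitely generated field form finitely many Frobenius orbits. For fields of prime degree, we show that the conjectures fail modulo every other unramified prime. The proof combines the Cartier operator with Hilbert modular forms modulo~$p$ that vanish to high order at the cusps and elliptic points.

\smallskip\noindent
\textbf{MSC 2020: Primary 14G35; Secondary 11F41, 11G35, 14G17}
\end{abstract}

\bigskip
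\noindent
Let $X$ be a variety of general type. In characteristic zero, Lang~\cite{Lan86} conjectured that $X$ has a proper closed subset that contains every subvariety not of general type, and all but finitely many points over any given finitely generated field. In characteristic~$p$, points on a variety defined over $\FF_p$ have to be counted up to Frobenius. Even then both statements can fail, since there are unirational surfaces of general type~\cite{Shi74}. The problem is to decide for which varieties they hold (see~\cite{AV96} for a discussion). There are finiteness theorems for subvarieties of abelian varieties~\cite{Hru96} and for varieties with ample cotangent bundle~\cite{GR18}. They do not apply to Hilbert modular varieties, which contain rational curves. Over~$\CC$, Rousseau and Touzet~\cite{RT18} proved the Green--Griffiths--Lang conjecture for all but finitely many Hilbert modular varieties of each dimension. In characteristic~$p$, Church~\cite{Chu25} showed that certain product-quotient surfaces have finitely many rational and elliptic curves \emph{of each degree}. He also observed that partial Frobenius maps can produce infinitely many such curves in total.

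We show that for Hilbert modular varieties the answer depends on the splitting of~$p$. Let $F$ be a totally real field of degree $d\ge 2$ with ring of integers $\cO$ and discriminant $D$. For a prime $p\nmid D$, let $X$ be the Hilbert modular variety over $\FF_p$ attached to $\SL_2(\cO)$. It is a coarse moduli space, and no level structure is imposed. We write $\Fr$ for its Frobenius endomorphism, and we measure degrees of curves with the determinant of the Hodge bundle.

\begin{maintheorem}\label{thm:geometric}
There is an absolute constant $C$ with the following property. If $p$ is inert in~$F$, then there is a proper closed subset $Z\subset X$ such that every subvariety $V$ of $X_{\overline{\FF}_p}$ with
\[
  V\not\subset Z \qquad\text{and}\qquad \dim V\ge C\,D^{-1/(4d)}
\]
is of general type.
\end{maintheorem}

If $D\ge C^{4d}$, then every subvariety of positive dimension satisfies the second condition, and Theorem~\ref{thm:geometric} is the geometric Lang conjecture for~$X$. In each degree this covers all but finitely many fields. For the same fields we obtain the arithmetic conjecture.

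\begin{maintheorem}\label{thm:arithmetic}
Suppose that $D\ge C^{4d}$ and that $p$ is inert in $F$. Then $Z$ can be chosen so that the following statements hold as well.
\begin{enumerate}
\item[(1)] Every curve $B\not\subset Z$ in $X_{\overline{\FF}_p}$ of geometric genus $g$ satisfies $\deg B\le d\,(2g-2)$.
\item[(2)] For every finitely generated field $K$ of characteristic $p$, there is a finite set $\Sigma\subset X(K)$ with $(X\setminus Z)(K)=\bigcup_{n\ge0}\Fr^n(\Sigma)$. In particular, $X(K)$ is not Zariski dense if the transcendence degree of $K$ is less than~$d$.
\end{enumerate}
\end{maintheorem}

The assumption on $p$ cannot be dropped.

\begin{maintheorem}\label{thm:dense}
Suppose that $p\nmid D$, and that $F$ has more primes above $p$ than each of its proper subfields. Then the rational curves on $X$ are Zariski dense, and $X(\FF_p(t))$ is Zariski dense in $X_{\FF_p(t)}$.
\end{maintheorem}

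\begin{maincorollary}\label{cor:criterion}
Suppose that $D\ge C^{4d}$, that $p\nmid D$, and that $\QQ$ is the only proper subfield of $F$ (for example, that $d$ is prime). Then the following are equivalent:
\begin{enumerate}
\item[(a)] The prime $p$ is inert in $F$.
\item[(b)] The subvarieties of positive dimension that are not of general type are not Zariski dense in~$X$.
\item[(c)] The rational curves are not Zariski dense in $X$.
\item[(d)] For every global function field $K$ of characteristic $p$, the set $X(K)$ is not Zariski dense.
\end{enumerate}
\end{maincorollary}

\begin{mainremarks}
(1) With finitely many exceptions for $F$, a Hilbert modular surface modulo $p\nmid D$ thus has finitely many rational and elliptic curves if $p$ is inert, and infinitely many if $p$ splits. The exceptions do not depend on~$p$. The primes $2$ and $3$, where there are wild quotient singularities, are included.

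(2) The variety $X$ in Corollary~\ref{cor:criterion} is of general type for every $p\nmid D$, because the case $V=X$ of the proof of Theorem~\ref{thm:geometric} does not use that $p$ is inert.

(3) Our set $Z$ contains the non-ordinary locus. This is unavoidable in Theorem~\ref{thm:arithmetic}, since that locus is covered by rational curves~\cite{TX16}.

(4) The constant $C$ is effective, and we have not optimized it. We do not prove the full conjectures when $D<C^{4d}$. We also leave open the ramified primes, and the non-inert primes that violate the hypothesis of Theorem~\ref{thm:dense}.
\end{mainremarks}

As in the complex case~\cite{Tsu86,RT18}, we multiply the $d$ tautological differential forms with a modular form of high vanishing order, which we find by a dimension count in the manner of Tai~\cite{Tai82} and Tsuyumine~\cite{Tsu85}. Two further difficulties arise in characteristic~$p$. The product must not vanish on the subvariety in question, which we deduce from the Cartier operator when $p$ is inert. Moreover, the vanishing order has to compensate for wild ramification.

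Section~\ref{sec:prelim} fixes notation and recalls the facts that we use. Section~\ref{sec:elliptic} describes and counts the elliptic points modulo~$p$, and Section~\ref{sec:vanishing} constructs the auxiliary modular form. Theorems~\ref{thm:geometric} and~\ref{thm:arithmetic} are proved in Section~\ref{sec:inert}, and Theorem~\ref{thm:dense} and Corollary~\ref{cor:criterion} in Section~\ref{sec:split}.

\section{Preliminaries}\label{sec:prelim}

We always assume that $p\nmid D$. Let $k=\overline{\FF}_p$, and let $W$ be its ring of Witt vectors. We write $\fd$ for the different of $F$, $h$ for its class number, and $\tr$ and $\Nm$ for trace and norm. Fix a ring homomorphism from the algebraic integers in $\CC$ to $k$. It identifies the real embeddings $\iota_1,\dots,\iota_d$ of $F$ with the homomorphisms $\cO\to k$. For $p\nmid n$, let $\zeta_n\in k$ be the image of $\exp(2\pi i/n)$.

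\subsection{Hilbert modular varieties}\label{ssec:varieties}

The facts in this subsection and the next can be found in~\cite{Rap78,Cha90} and~\cite[Chapter~I]{Kat78}. The variety $X$ is the coarse moduli space over $\FF_p$ of $d$-dimensional abelian varieties $A$ with an action of $\cO$ and a polarization $A\otimes_\cO\fd\cong A^\vee$. We write $\Aut(A)$ for the finite group of automorphisms that respect these structures.

Set $N=3$ if $p\ne3$, and $N=4$ if $p=3$. Let $\cY$ be the fine moduli scheme over $W$ obtained by adding a symplectic level~$N$ structure. It is smooth of relative dimension $d$ with geometrically connected fibers, and its complex points are $\Gamma(N)\backslash\HS^d$. Let $Y$ be its special fiber. The group
\[
  G:=\SL_2(\cO/N\cO)/\{\pm1\}
\]
acts on $\cY$, the stabilizer of a geometric point is $\Aut(A)/\{\pm1\}$, and $X_k=Y/G$.

Fix a smooth $G$-equivariant toroidal compactification $\Yb$ of $Y$. The Hodge bundle on $\Yb$ is a sum of line bundles $\omega_1,\dots,\omega_d$, where $\cO$ acts on $\omega_j$ through $\iota_j$. Put $\lambda=\omega_1\otimes\dots\otimes\omega_d$. The Kodaira--Spencer map is a $G$-equivariant isomorphism
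\begin{equation}\label{eq:KS}
  \omega_1^{2}\oplus\dots\oplus\omega_d^{2}\;\cong\;\Omega^1_{\Yb}(\log),
\end{equation}
with logarithmic poles along the boundary. We regard its components as $G$-invariant sections $\eta_j$ of $\Omega^1_{\Yb}(\log)\otimes\omega_j^{-2}$.

Each of the $h$ cusps of $X$ comes with a fractional ideal $\fm$, whose dual is $\fm^\vee=\fm^{-1}\fd^{-1}$. Above this cusp, $\Yb$ is formally a torus embedding with characters $q^\nu$ for $\nu\in N^{-1}\fm$, and its cones are spanned by totally positive elements of $\fm^\vee$. No totally positive unit other than $1$ preserves such a cone. Hence the stabilizer in $G$ of a boundary point lies in a group of translations $\fm^\vee/N\fm^\vee$.

\subsection{Hilbert modular forms}

Let $M_{2\ell}=H^0(\Yb,\lambda^{2\ell})^G$ be the space of Hilbert modular forms of weight $2\ell$ over~$k$. At each cusp, a form $\Phi\in M_{2\ell}$ has an expansion $\sum_\nu c(\nu)q^\nu$ with respect to a local generator of $\lambda^{2\ell}$. Here $\nu\in\fm$ is zero or totally positive, and $c(\varepsilon^2\nu)=c(\nu)$ for $\varepsilon\in\cO^\times$. The expansion of a nonzero form is nonzero. Since $\lambda$ is ample on the minimal compactification, $M_{2\ell}$ embeds $X_k$ into a projective space if $\ell$ is sufficiently divisible.

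The $G$-invariant forms over $W$ are a saturated submodule of all forms over $W$. Thus $\dim M_{2\ell}$ is at least the corresponding dimension over $\CC$, which is asymptotic to $2|\zeta_F(-1)|\,\ell^d$ by~\cite{Shi63}. The functional equation of $\zeta_F$ gives
\begin{equation}\label{eq:dimension}
  \dim M_{2\ell}\;\ge\;\big(2+o(1)\big)\,\frac{D^{3/2}}{(2\pi^2)^d}\,\ell^d .
\end{equation}
Here and below, $o(1)$ refers to $\ell\to\infty$ with $F$ and $p$ fixed.

\subsection{Valuations}\label{ssec:valuations}

Let $K$ be a finitely generated field over $k$. A discrete valuation $v$ of $K$ is \emph{divisorial} if its ring $R_v$ is the local ring of a prime divisor on a normal $k$-variety with function field~$K$. A variety $V$ of dimension $r$ is \emph{of general type} if, for some $n$, the elements of $(\Omega^r_{k(V)})^{\otimes n}$ that are regular at all divisorial valuations define a map that is birational onto its image. If $V$ has a smooth projective model, then this is the usual notion.

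Let $Y^\circ\subset Y$ be the locus where $G$ acts freely, and let $x$ be a $K$-point of $Y^\circ/G$. A point in the fiber over $x$ gives a Galois extension $L/K$ with group $H\subset G$, and an $H$-equivariant point $y\in Y(L)$. We call $(L,y)$ a \emph{lift} of~$x$. Let $w$ be a valuation of $L$ with value group $\ZZ$ that lies over a divisorial valuation $v$ of $K$. It has a center on $\Yb$ via~$y$. We define $w(\Phi)\ge0$ for $\Phi\in M_{2\ell}$ by means of a generator of $\lambda^{2\ell}$ at that center, and we set
\begin{equation}\label{eq:delta}
  \delta(w):=
  \begin{cases}
    \text{the ramification index of $w$ over $v$}, & \text{if the center is on the boundary;}\\
    \text{the exponent of the different of $w$ over $v$}, & \text{if the center is in $Y$.}
  \end{cases}
\end{equation}

\section{Elliptic points modulo $p$}\label{sec:elliptic}

An \emph{elliptic pair} is a pair $(z,\sigma)$ with $z\in Y(k)$, $1\ne\sigma\in G$, and $\sigma z=z$. We first determine the local structure of such pairs.

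\begin{lemma}\label{la:local}
Let $(z,\sigma)$ be an elliptic pair, and let $n$ be the order of $\sigma$.
\begin{enumerate}
\item[(1)] The stabilizer $G_z$ has order at most $16d^2$. Its nontrivial $p$-subgroups have exponent $p$ and order at most~$4$.
\item[(2)] If $p\nmid n$, then the eigenvalues of $\sigma$ on the cotangent space at $z$ are $\zeta_n^{a_1},\dots,\zeta_n^{a_d}$, where $0<a_j<n$ and $\prod_j (a_j/n)\ge(2\pi)^{-d}$.
\item[(3)] The point $z$ is isolated in the fixed locus of $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be the abelian variety at $z$, and let $u\in\Aut(A)$ represent $\sigma$. For a prime $p'\ne p$, the Tate module of $A$ is free of rank two over $\cO\otimes\ZZ_{p'}$, and $u$ acts on it with determinant~$1$ and trace $t\in\cO$. As $u\neq\pm1$ has finite order, all conjugates of $t$ lie in $(-2,2)$. Hence $F[u]$ is a CM field of degree $2d$, in which $u^2$ is a primitive $n$th root of unity. In particular $\varphi(n)\le 2d$, and so $n\le 8d^2$.

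(1) An embedding of $F$ into $\overline{\QQ}_{p'}\cong\CC$ gives a homomorphism $\Aut(A)\to\SL_2(\CC)$, which is injective by the statement on traces. Thus $G_z$ is cyclic, dihedral, or of order at most $60$, and $|G_z|\le16d^2$. Suppose that $n$ is a power of $p$. The field $\QQ(u+u^{-1})\subset F$ is then totally ramified at $p$, so it equals $\QQ$. This forces $n=p\in\{2,3\}$. Finally, a finite subgroup of $\mathrm{PSL}_2(\CC)$ of exponent $2$ or $3$ has order at most~$4$.

(2) The automorphism $u$ acts on the fiber of $\omega_j$ through a homomorphism $\cO[u]\to k$ that extends~$\iota_j$. By~\eqref{eq:KS}, the eigenvalues of $\sigma$ are the images of $u^{\pm2}$ under these homomorphisms. If $p\nmid n$, then they are $\zeta_n^{a_j}$ with $2-2\cos(2\pi a_j/n)=\iota_j(4-t^2)$. Therefore
\[
  \prod_j (2\pi a_j/n)^2\;\ge\;\Nm(4-t^2)\;\ge\;1 .
\]

(3) If $n$ is not a power of $p$, then $1-u^2$ is invertible modulo $p$. Hence $1$ is not an eigenvalue of $\sigma$, and $z$ is isolated. It remains to treat $n=p\in\{2,3\}$. Suppose that $\sigma$ fixes every point of a smooth locally closed curve $B\subset Y$. The universal abelian scheme over $B$ then has an $\cO$-linear automorphism $u$ with $u^2+1=0$ if $p=2$, and with $u^2+u+1=0$ if $p=3$. The ring $W\otimes\ZZ[u]$ is a discrete valuation ring, which is ramified of degree two over $W$ and has the uniformizer $\varpi=1-u$.

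At each point of $B(k)$, the $\iota_j$-part of the first crystalline cohomology is free of rank two over $W$, and hence free of rank one over $W\otimes\ZZ[u]$. The $\iota_j$-part of $H^1_{\mathrm{dR}}$ is therefore isomorphic to $k[\varpi]/(\varpi^2)$, whose only $\varpi$-stable line is the image of~$\varpi$. It follows that the Hodge bundle on $B$ equals $\varpi H^1_{\mathrm{dR}}$. This subbundle is stable under the Gauss--Manin connection, so the Kodaira--Spencer map of $B$ vanishes. That contradicts~\eqref{eq:KS}.
\end{proof}

For an elliptic pair, let $J_{z,\sigma}\subset\cO_{Y,z}$ be the ideal generated by the elements $\sigma f-f$. It suffices to let $f$ run through $d$ local coordinates. By Lemma~\ref{la:local}, the colength $\mu(z,\sigma)$ of this ideal is finite.

\begin{lemma}\label{la:count}
There is an absolute constant $c_1$ such that $\sum\mu(z,\sigma)\le c_1^d\,D^{5/4}$, where the sum is over representatives of the $G$-orbits of elliptic pairs.
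\end{lemma}

\begin{proof}
Near $z$, the fixed scheme of $\sigma$ on $\cY$ is defined by $d$ equations, and its special fiber has dimension zero. Its completed local ring is thus finite and flat of rank $\mu(z,\sigma)$ over~$W$. Fixed schemes are smooth in characteristic zero, so $z$ is the reduction of $\mu(z,\sigma)$ distinct geometric fixed points of $\sigma$. The number of elliptic pairs in characteristic zero is at most $|G|\,n_F$, where $n_F$ is the number of conjugacy classes of elements $u\ne\pm1$ of finite order in $\SL_2(\cO)$. Each orbit in characteristic~$p$ has at least $|G|/(16d^2)$ elements. Hence the sum is at most $16d^2n_F$.

Such an element $u$ has order at most $8d^2$, which leaves at most $64d^4$ values for its trace $t$. Fix $t$, let $R=\cO[u]$, and let $E$ be the fraction field of~$R$. The $\mathrm{GL}_2(\cO)$-class of $u$ is determined by the $R$-module $\cO^2$. It splits into at most $[\cO^\times:\cO^{\times2}]=2^d$ classes under $\SL_2(\cO)$. The module is isomorphic to an $R$-lattice $\Lambda\subset E$, and we may assume that $\cO_E\Lambda$ is one of $h_E$ fixed representatives of the ideal classes of~$E$. Since $(u-u^{-1})\cO_E\subset R$, we have
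\[
  (u-u^{-1})\,\cO_E\Lambda\;\subset\;\Lambda\;\subset\;\cO_E\Lambda .
\]
The quotient of the outer terms has order $\Nm(4-t^2)\le4^d$, and the image of $\Lambda$ in it is generated by two elements over $\cO$. So there are at most $16^dh_E$ modules.

The discriminant of $E$ satisfies $|D_E|\le4^dD^2$. By Minkowski's theorem, every ideal class contains an integral ideal of norm at most $|D_E|^{1/2}$, whence
\[
  h_E\;\le\;\zeta_E(5/4)\,|D_E|^{5/8}\;\le\;5^{2d}\,(4^dD^2)^{5/8}.
\]
The product of these bounds has the required form.
\end{proof}

\section{Vanishing orders of Hilbert modular forms}\label{sec:vanishing}

We keep the notation of \S\ref{ssec:valuations}, and we let $\varpi$ be a uniformizer of $w$. The first lemma shows that $\delta(w)$ bounds the poles that a differential form acquires when it descends from $L$ to~$K$.

\begin{lemma}\label{la:poles}
Let $\eta$ be a section of $\Omega^r_{\Yb}(\log)$ near the center of $w$. Then
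\[
  \varpi^{\delta(w)}\,y^*\eta\;\in\;R_w\otimes_{R_v}\Omega^r_{R_v}.
\]
If the center is on the boundary, then $\delta(w)\le N$.
\end{lemma}

\begin{proof}
Both $R_v$ and $R_w$ are localizations of smooth $k$-algebras. Suppose that the center is in $Y$, so that $y^*\eta\in\Omega^r_{R_w}$. The map $R_w\otimes\Omega^1_{R_v}\to\Omega^1_{R_w}$ is an injection of free modules of the same rank. Its determinant generates the different, because the K\"ahler and Dedekind differents of a complete intersection agree~\cite[\S10]{Kun86}. By the theory of elementary divisors, the determinant annihilates the cokernel of each exterior power of this map.

Suppose that the center is on the boundary. The inertia group of $w$ fixes a boundary point, so its exponent divides $N$. Hence $w$ is tamely ramified, the inertia group is cyclic, and $\delta(w)$ divides $N$. Tameness gives $y^*\eta\in\Omega^r_{R_w}(\log)=R_w\otimes\Omega^r_{R_v}(\log)$. A uniformizer of $v$ has valuation $\delta(w)$ at $w$, and it multiplies $\Omega^r_{R_v}(\log)$ into $\Omega^r_{R_v}$.
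\end{proof}

Let $I$ be the inertia group of $w$. The character $\chi:I\to k^\times$ given by $\chi(\sigma)\equiv\sigma\varpi/\varpi$ has a $p$-group $P$ as its kernel. For $\sigma$ in the decomposition group, put $i(\sigma)=\min_{f\in R_w}w(\sigma f-f)$. The residue fields need not be perfect, so we include a proof of the following form of Hilbert's formula.

\begin{lemma}\label{la:different}
If the center of $w$ is in $Y$, then $\delta(w)\le|I|-|P|+\sum_{1\ne\sigma\in P}i(\sigma)$.
\end{lemma}

\begin{proof}
For each $\sigma\ne1$ in the decomposition group, the $f\in R_w$ with $w(\sigma f-f)>i(\sigma)$ form a proper $k$-subspace. Since $k$ is infinite, some $f$ avoids all of these subspaces. It generates the extension of completions, so the different divides $\prod_{\sigma\ne1}(f-\sigma f)$. Now use that $i(\sigma)=0$ outside $I$, and that $i(\sigma)=1$ on $I\setminus P$.
\end{proof}

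We can now construct one modular form that compensates for all these poles.

\begin{proposition}\label{prop:form}
There is an absolute constant $C$ such that the following holds with
\[
  \rho:=2\,D^{1/(4d)}/C .
\]
For all large $\ell$, there is a nonzero $\Phi\in M_{2\ell}$ that satisfies
\begin{equation}\label{eq:order}
  w(\Phi)\;\ge\;\rho\,d\,\ell\;\delta(w)
\end{equation}
for all $K$, $x$, $(L,y)$, and $w$ as in \S\ref{ssec:valuations}.
\end{proposition}

\begin{proof}
For the moment let $\rho>0$ be arbitrary, and put $m=\rho d\ell$. Note that $m^d/d!\le(3\rho\ell)^d$. We impose three types of linear conditions on $\Phi\in M_{2\ell}$. Conditions (ii) and (iii) are imposed at one elliptic pair in each $G$-orbit. Since $\Phi$ is $G$-invariant, they then hold at all pairs.

(i) \emph{At each cusp, $c(\nu)=0$ if $\nu=0$ or $\Nm(\nu\fm^{-1})<D(\rho\ell)^d$.}

For a given cusp, the integral ideals $\nu\fm^{-1}$ lie in one ideal class, and each of them arises from at most $2^d$ elements $\nu$ modulo squares of units. Summing over the $h$ cusps, we find at most $(2^d\kappa D+o(1))(\rho\ell)^d$ conditions, where $\kappa$ is the residue of $\zeta_F$ at~$1$. Louboutin's bound $\kappa\le\big(\mathrm{e}\log D/(2d-2)\big)^{d-1}$ from~\cite{Lou00} implies $\kappa\le2^dD^{1/4}$. So there are at most $(4^dD^{5/4}+o(1))(\rho\ell)^d$ conditions.

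(ii) \emph{Let $(z,\sigma)$ be an elliptic pair with $\sigma$ of order $n$ prime to $p$. Choose local coordinates $z_1,\dots,z_d$ at $z$ with $\sigma z_j=\zeta_n^{a_j}z_j$, where $0<a_j<n$. Then $\Phi$ lies in the ideal generated by the monomials $z_1^{b_1}\cdots z_d^{b_d}$ with $\sum_j a_jb_j\ge8mn$.}

By Lemma~\ref{la:local}(2), the number of conditions at this pair is
\[
  \big(1+o(1)\big)\frac{(8mn)^d}{d!\,a_1\cdots a_d}\;\le\;\big(1+o(1)\big)(48\pi\rho\ell)^d .
\]

(iii) \emph{Let $(z,\sigma)$ be an elliptic pair with $\sigma$ of order $p$. Then $\Phi$ lies in $J_{z,\sigma}^{\lceil6m\rceil}$.}

The ideal $J_{z,\sigma}$ is generated by a regular sequence of length $d$. Hence the number of conditions at this pair is
\[
  \mu(z,\sigma)\binom{\lceil6m\rceil+d-1}{d}\;\le\;\big(1+o(1)\big)\,\mu(z,\sigma)\,(18\rho\ell)^d .
\]

By Lemma~\ref{la:count}, the total number of conditions is at most $(1+o(1))\,c_2^d\,D^{5/4}(\rho\ell)^d$ with an absolute constant $c_2$. Set $C=4\pi^2c_2$, and let $\rho$ be as in the statement. The total is then asymptotically at most half of the right-hand side of~\eqref{eq:dimension}. So a nonzero $\Phi$ satisfying (i)--(iii) exists for all large~$\ell$.

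It remains to verify~\eqref{eq:order}. Suppose that the center of $w$ is on the boundary. Then $w(q^\nu)=N\tr(\nu\xi)$ for a totally positive $\xi\in\fm^\vee$, and $\Nm(\xi)\ge1/(D\,\Nm(\fm))$. If $c(\nu)\ne0$, then (i) and the inequality of arithmetic and geometric means give
\[
  \tr(\nu\xi)\;\ge\;d\,\big(\Nm(\nu\fm^{-1})/D\big)^{1/d}\;\ge\;m .
\]
Hence $w(\Phi)\ge Nm\ge m\,\delta(w)$ by Lemma~\ref{la:poles}.

Suppose that the center is in $Y$. If $I$ is trivial, then $\delta(w)=0$. Otherwise the center is a closed point $z$ by Lemma~\ref{la:local}(3), and $I\subset G_z$. Put $n=|I|/|P|$. Let $s$ be the maximum of $i(\sigma)$ for $1\ne\sigma\in P$, and let $s=0$ if $P$ is trivial. Lemmas~\ref{la:local}(1) and~\ref{la:different} give
\begin{equation}\label{eq:delta-bound}
  \delta(w)\;\le\;4(n-1)+3s .
\end{equation}

If $n>1$, then $I$ contains an element $\sigma$ of order $n$ with $\chi(\sigma)=\zeta_n$. Consider the coordinates $z_j$ in (ii) for the pair $(z,\sigma)$. Since $\sigma$ acts trivially on the residue field of $w$, either $y^*z_j=0$ or $w(y^*z_j)\equiv a_j\pmod n$. In both cases $w(y^*z_j)\ge a_j$, and hence $w(\Phi)\ge8mn$. Thus $w(\Phi)\ge8m(n-1)$ for every value of~$n$.

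If $P$ is nontrivial, then $s=i(\sigma)$ for some $\sigma$ of order $p$. Every element of $y^*J_{z,\sigma}$ has valuation at least $s$, so (iii) gives $w(\Phi)\ge6ms$. This also holds if $P$ is trivial. The average of the two bounds, together with~\eqref{eq:delta-bound}, yields~\eqref{eq:order}.
\end{proof}

\section{Differential forms at inert primes}\label{sec:inert}

From now until the end of this section, $p$ is inert. We index the homomorphisms $\iota_j:\cO\to k$ by $j\in\ZZ/d\ZZ$ in such a way that $\iota_{j+1}(a)=\iota_j(a)^p$. For $S\subset\ZZ/d\ZZ$, write $\eta_S=\bigwedge_{j\in S}\eta_j$.

The next lemma is the only place where we use that $p$ is inert. It is related to the fact that the tautological foliations of $Y$ are not $p$-closed in this case (see~\cite{GdS22}).

\begin{lemma}\label{la:cartier}
Let $L$ be a finitely generated field over $k$, and let $y\in Y(L)$ be an ordinary point. If $y^*\eta_S\ne0$, then $y^*\eta_{S+j}\ne0$ for all $j\in\ZZ/d\ZZ$.
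\end{lemma}

\begin{proof}
Let $\mathrm{Ig}$ be the Igusa cover of the ordinary locus of $Y$, which parametrizes $\cO$-linear embeddings $\mu_p\otimes\fd^{-1}\to A$. It is an \'etale torsor under $(\cO/p\cO)^\times$. On $\mathrm{Ig}$ the Hodge bundle has a canonical generator over $\cO\otimes\cO_{\mathrm{Ig}}$, which trivializes each $\omega_j$. Hence \eqref{eq:KS} gives a $k$-linear map
\[
  \theta:\cO\otimes k\longrightarrow H^0(\mathrm{Ig},\Omega^1),
\]
which sends the $j$th idempotent to $\eta_j$.

Let $a\in\cO$. On the Tate abelian variety with torus $\Gm\otimes\fd^{-1}$, we have $\theta(a)=dq^a/q^a$ by~\cite[\S1.1]{Kat78}. So $\theta(a)$ is closed and fixed by the Cartier operator on one component of $\mathrm{Ig}$. The same holds on all components, because $(\cO/p\cO)^\times$ permutes them transitively and preserves $\theta(\cO)$. By Cartier's theorem~\cite[Chapter~0, \S2]{Ill79}, the form $\theta(a)$ is \'etale locally the logarithmic differential of a unit.

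We may replace $L$ by a finite separable extension, and so we may assume that $y$ lifts to $\mathrm{Ig}$ and that $y^*\theta(a_i)=\dlog f_i$ with $f_i\in L^\times$. Here $a_1,\dots,a_d$ is an $\FF_p$-basis of $\cO/p\cO$. Let $b_1,\dots,b_d$ be the dual basis with respect to the trace form. The $j$th idempotent is $\sum_i a_i\otimes\iota_j(b_i)$, so that
\[
  y^*\eta_j=\sum_i\iota_j(b_i)\dlog f_i .
\]
For a subset $T\subset\{1,\dots,d\}$, write $\dlog f_T=\bigwedge_{i\in T}\dlog f_i$. Taking exterior products, we find constants $c_T\in k$ with
\[
  y^*\eta_S=\sum_T c_T\dlog f_T
  \qquad\text{and}\qquad
  y^*\eta_{S+1}=\pm\sum_T c_T^{\,p}\dlog f_T .
\]
The Cartier operator of $L$ is $p^{-1}$-linear and fixes each $\dlog f_T$. It therefore maps $y^*\eta_{S+1}$ to $\pm y^*\eta_S$. Hence $y^*\eta_{S+1}\ne0$, and we conclude by induction.
\end{proof}

Fix $\Phi$ as in Proposition~\ref{prop:form}, with $\ell$ so divisible that a basis $\Psi_0,\dots,\Psi_b$ of $M_{2\ell}$ embeds~$X_k$. Let $Z$ be the union of the zero locus of $\Phi$, the non-ordinary locus, the image of the finite set $Y\setminus Y^\circ$, and their conjugates over $\FF_p$. It is a proper closed subset of~$X$.

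\begin{proof}[Proof of Theorem~\ref{thm:geometric}]
Let $r=\dim V$. The assumption on the dimension says that $r\rho\ge2$. Put $K=k(V)$, and let $(L,y)$ be a lift of the generic point of $V$. Then $L$ is the function field of a subvariety of $Y$, so the forms $y^*\eta_j$ span $\Omega^1_L$. Choose $S$ with $|S|=r$ and $y^*\eta_S\ne0$. Each index occurs in exactly $r$ of the $d$ translates $S+j$. By Lemma~\ref{la:cartier},
\[
  \Theta:=\bigotimes_{j\in\ZZ/d\ZZ}y^*\eta_{S+j}\;\in\;(\Omega^r_L)^{\otimes d}\otimes y^*\lambda^{-2r}
\]
is nonzero. For $\Psi\in M_{2r\ell}$, the element
\[
  y^*(\Phi^r\Psi)\,\Theta^{2\ell}\;\in\;(\Omega^r_L)^{\otimes 2d\ell}
\]
is invariant under $H$, and hence it lies in $(\Omega^r_K)^{\otimes 2d\ell}$. It is regular at every divisorial valuation of $K$ by Lemma~\ref{la:poles}, because
\[
  w(\Phi^r\Psi)\;\ge\;r\rho\,d\ell\,\delta(w)\;\ge\;2d\ell\,\delta(w).
\]
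Since $y^*\Phi\ne0$, the quotients of these pluricanonical forms are the quotients of the forms $\Psi$ on $V$. They generate $K$, and so $V$ is of general type.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arithmetic}]
The assumption on $D$ says that $\rho\ge2$.

(1) Keep the notation of the previous proof, with $V=B$ and $r=1$. By definition, $[L:K]\deg B$ is the degree of $y^*\lambda$ on the smooth projective curve with function field $L$. Consider the nonzero element $\vartheta=y^*\Phi\,\Theta^\ell$ of $(\Omega^1_K)^{\otimes d\ell}$. Let $w$ lie over $v$ with ramification index $e_w$. Lemma~\ref{la:poles} and~\eqref{eq:order} give
\[
  e_w\,v(\vartheta)\;\ge\;w(\Phi)-d\ell\,\delta(w)\;\ge\;\tfrac12\,w(\Phi).
\]
Summing over all $w$ and dividing by $[L:K]$, we obtain $d\ell\,(2g-2)\ge\ell\deg B$.

(2) Let $k_0$ be the algebraic closure of $\FF_p$ in $K$. It is a finite field, and $k_0=\bigcap_nK^{p^n}$. Call $x\in X(K)$ \emph{primitive} if the map $x^*\Omega^1_X\to\Omega^1_K$ is nonzero. If $x$ is not primitive, then its affine coordinates are $p$th powers, so $x\in\Fr(X(K))$. The set $Z$ is defined over $\FF_p$. Hence every point of $(X\setminus Z)(K)$ either lies in the finite set $X(k_0)$, or is a Frobenius iterate of a primitive point outside~$Z$. It suffices to show that there are only finitely many primitive points outside~$Z$.

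Primitive points remain primitive under finite extensions of $k_0$. We may thus assume that $Y$, the action of $G$, the $\eta_j$, $\Phi$, and the $\Psi_i$ are defined over~$k_0$. Let $U$ be the smooth locus of a normal projective model of $K$ over $k_0$. Its complement has codimension at least two, so
\[
  \mathcal{S}:=H^0\big(U,\Sym^{2d\ell}\Omega^1_U\big)
\]
is a finite dimensional vector space over $k_0$. In particular, $\mathcal S$ is a finite set.

Let $x$ be a primitive point outside $Z$, and let $(L,y)$ be a lift of $x$ over the field $Kk$. Some $y^*\eta_j$ is nonzero, and so all of them are nonzero by Lemma~\ref{la:cartier}. The $G$-invariant symmetric differentials
\[
  \Phi\,\Psi_i\,(\eta_1\cdots\eta_d)^{2\ell},\qquad 0\le i\le b,
\]
descend to $Y^\circ/G$ over $k_0$. Let $\vartheta_i(x)\in\Sym^{2d\ell}\Omega^1_K$ be their pullbacks along $x$. Since $w(\Phi)\ge2d\ell\,\delta(w)$, Lemma~\ref{la:poles} shows that they are regular at all prime divisors of $U_k$. Hence they lie in $\mathcal S$. They are not all zero, and
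\[
  \big(\vartheta_0(x):\dots:\vartheta_b(x)\big)=\big(\Psi_0(x):\dots:\Psi_b(x)\big).
\]
As the $\Psi_i$ embed $X_k$, the point $x$ is determined by an element of the finite set $\mathcal S^{b+1}$.

For the last assertion, note that all Frobenius iterates of $x$ lie on the closure of the image of $x$ in $X$. Its dimension is at most the transcendence degree of~$K$.
\end{proof}

\section{Rational curves at non-inert primes}\label{sec:split}

We now apply partial Frobenius isogenies to the modular curve in $X$, as Church~\cite{Chu25} does for curves on product-quotient surfaces. Density of the resulting curves is detected by specializing $q$-expansions. We use the theorem on unit equations~\cite{Eve84}: up to scaling, a homogeneous linear equation has only finitely many solutions in a given finitely generated multiplicative group of algebraic numbers such that no proper subsum vanishes.

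\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Consider the ideals $\prod_{\fq\mid p}\fq^{a_\fq}$. If such an ideal is generated by an element of a subfield $F_0$, then $a_\fq$ depends only on the prime of $F_0$ below $\fq$. For $F_0\ne F$, the hypothesis says that this is a proper linear condition on the exponents. So there is an integral ideal $\fr$, divisible only by primes above $p$, such that no $\fr^n$ with $n\ne0$ is generated by an element of a proper subfield. Replacing $\fr$ by a power, we may assume that each $\fr^n$ has a totally positive generator $\alpha_n$. We multiply by squares of units so that the elements $\alpha_n/\Nm(\alpha_n)^{1/d}$ lie in a fixed compact subset of the totally positive cone.

Let $K=\FF_p(t)$, and let $E/K$ be an elliptic curve with $j$-invariant $t$ and split multiplicative reduction at infinity. Let $q_E$ be its Tate parameter. The ordinary abelian variety $A=E\otimes\fd^{-1}$ defines a point of $X(K)$. For $n\ge1$, let $A_n$ be the quotient of $A$ by the identity component of $A[\alpha_n]$. This component is its own annihilator under the Weil pairing. Hence $\alpha_n$ times the polarization of $A$ descends to $A_n$, and we obtain a point $x_n\in X(K)$.

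At infinity, $A=(\Gm\otimes\fd^{-1})/(q_E\otimes\fd^{-1})$, and the identity component of $A[\alpha_n]$ is the kernel of $\alpha_n$ on the torus. Thus
\[
  A_n=(\Gm\otimes\fd^{-1})\big/(q_E\otimes\alpha_n\fd^{-1}).
\]
In particular, $x_n$ is not constant, and the closure $B_n$ of its image is a rational curve. Moreover, a modular form $\Psi$ with expansion $\sum_{\nu\in\fd^{-1}}c(\nu)q^\nu$ at the standard cusp takes the value
\begin{equation}\label{eq:specialization}
  \sum_\nu c(\nu)\,q_E^{\tr(\nu\alpha_n)}
\end{equation}
at $x_n$.

Suppose that the curves $B_n$ are not Zariski dense. Then some $\Psi\ne0$ vanishes at all $x_n$. By~\eqref{eq:specialization}, for each $n$ the minimum of $\tr(\nu\alpha_n)$ over all $\nu$ with $c(\nu)\ne0$ is attained at least twice. Our normalization of $\alpha_n$ bounds the traces of the minimizing $\nu$ independently of $n$, so these $\nu$ lie in a finite set. Hence there is a nonzero $\beta\in F$ such that
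\[
  \sum_{j=1}^d\iota_j(\beta)\,\iota_j(\alpha_n)=\tr(\beta\alpha_n)=0
\]
for infinitely many $n$, where the $\iota_j$ are now the real embeddings. For infinitely many of these $n$, the same set of indices gives a minimal vanishing subsum. This set contains two indices $j\ne j'$. The numbers $\iota_j(\alpha_n)$ are units outside $p$, so the theorem on unit equations leaves finitely many values for $\iota_j(\alpha_n)/\iota_{j'}(\alpha_n)$. Choose $n\ne n'$ with the same value. Then $\iota_j$ and $\iota_{j'}$ agree on $\alpha_n/\alpha_{n'}$. This element lies in a proper subfield and generates $\fr^{n-n'}$, which contradicts the choice of~$\fr$.

So the curves $B_n$ are Zariski dense. The Frobenius iterates of $x_n$ are infinitely many distinct $K$-points of $B_n$, and hence they are dense in $(B_n)_K$. Therefore $X(K)$ is dense in~$X_K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:criterion}]
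If $p$ is inert, then Theorems~\ref{thm:geometric} and~\ref{thm:arithmetic} give (b), (c), and (d). If $p$ is not inert, then $F$ has at least two primes above $p$. Theorem~\ref{thm:dense} then shows that (b), (c), and (d) all fail.
\end{proof}

\begin{thebibliography}{GdS22}
\small

\bibitem[AV96]{AV96} D.~Abramovich and J.~F.~Voloch, \emph{Lang's conjectures, fibered powers, and uniformity}, New York J. Math. 2 (1996).

\bibitem[Cha90]{Cha90} C.-L.~Chai, \emph{Arithmetic minimal compactification of the Hilbert--Blumenthal moduli spaces}, Ann. of Math. 131 (1990).

\bibitem[Chu25]{Chu25} B.~Church, \emph{Obstructions to unirationality for product-quotient surfaces over $\overline{\FF}_p$}, arXiv:2508.14876.

\bibitem[Eve84]{Eve84} J.-H.~Evertse, \emph{On sums of $S$-units and linear recurrences}, Compositio Math. 53 (1984).

\bibitem[GdS22]{GdS22} E.~Z.~Goren and E.~de Shalit, \emph{Foliations on Shimura varieties in positive characteristic}, preprint, 2022.

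\bibitem[GR18]{GR18} H.~Gillet and D.~R\"ossler, \emph{Rational points of varieties with ample cotangent bundle over function fields}, Math. Ann. 371 (2018).

\bibitem[Hru96]{Hru96} E.~Hrushovski, \emph{The Mordell--Lang conjecture for function fields}, J. Amer. Math. Soc. 9 (1996).

\bibitem[Ill79]{Ill79} L.~Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).

\bibitem[Kat78]{Kat78} N.~M.~Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent. Math. 49 (1978).

\bibitem[Kun86]{Kun86} E.~Kunz, \emph{K\"ahler differentials}, Vieweg, 1986.

\bibitem[Lan86]{Lan86} S.~Lang, \emph{Hyperbolic and Diophantine analysis}, Bull. Amer. Math. Soc. 14 (1986).

\bibitem[Lou00]{Lou00} S.~Louboutin, \emph{Explicit bounds for residues of Dedekind zeta functions, values of $L$-functions at $s=1$, and relative class numbers}, J. Number Theory 85 (2000).

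\bibitem[Rap78]{Rap78} M.~Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compositio Math. 36 (1978).

\bibitem[RT18]{RT18} E.~Rousseau and F.~Touzet, \emph{Curves in Hilbert modular varieties}, Asian J. Math. 22 (2018), arXiv:1501.03261.

\bibitem[Shi63]{Shi63} H.~Shimizu, \emph{On discontinuous groups operating on the product of the upper half planes}, Ann. of Math. 77 (1963).

\bibitem[Shi74]{Shi74} T.~Shioda, \emph{An example of unirational surfaces in characteristic $p$}, Math. Ann. 211 (1974).

\bibitem[Tai82]{Tai82} Y.-S.~Tai, \emph{On the Kodaira dimension of the moduli space of abelian varieties}, Invent. Math. 68 (1982).

\bibitem[Tsu85]{Tsu85} S.~Tsuyumine, \emph{On the Kodaira dimensions of Hilbert modular varieties}, Invent. Math. 80 (1985).

\bibitem[Tsu86]{Tsu86} S.~Tsuyumine, \emph{Multitensors of differential forms on the Hilbert modular variety and on its subvarieties}, Math. Ann. 274 (1986).

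\bibitem[TX16]{TX16} Y.~Tian and L.~Xiao, \emph{On Goren--Oort stratification for quaternionic Shimura varieties}, Compos. Math. 152 (2016).

\end{thebibliography}

\end{document}
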